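\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\de}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cut}{\operatorname{cut}}

\begin{document}

\title[Radiality of least energy monopoles]{On the radiality of least energy magnetic monopoles for large Higgs coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

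\begin{abstract}
We consider the $SU(2)$ Yang--Mills--Higgs energy
$$\int_{\R^3}\frac12|B|^2+\frac12|D\Phi|^2+\frac\la4(1-|\Phi|^2)^2\,dx$$
on all configurations of magnetic charge one, with no symmetry assumption. We prove that for every sufficiently large $\la$ the infimum is attained, and that the only minimizer, up to translations and gauge transformations, is the spherically symmetric 't~Hooft--Polyakov monopole.
\end{abstract}

\maketitle

The classical mass of the magnetic monopole in $SU(2)$ Yang--Mills--Higgs theory is given by the minimization problem
\begin{equation}\label{I}
I_\la=\inf_{N(A,\Phi)=1}\E_\la(A,\Phi),\qquad \la>0,
\end{equation}
where
$$\E_\la(A,\Phi)=\int_{\R^3}\frac12|B|^2+\frac12|D\Phi|^2+\frac\la4(1-|\Phi|^2)^2,\qquad N(A,\Phi)=\frac1{4\pi}\int_{\R^3}B_i\cdot D_i\Phi .$$
Here $A_1,A_2,A_3,\Phi\in H^1_{loc}(\R^3;\R^3)$, repeated indices are summed, and
$$D_i=\de_i+A_i\times,\qquad F_{ij}=\de_iA_j-\de_jA_i+A_i\times A_j,\qquad B_i=-\tfrac12\epsilon_{ijk}F_{jk}.$$
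The charge $N$ is an integer whenever the energy is finite \cite{G}. Both quantities are invariant under translations and under gauge transformations in $H^2_{loc}(\R^3;SO(3))$. We write ${\mathcal M}_\la$ for the set of minimizers of \eqref{I}. They solve
\begin{equation}\label{EL}
D_iD_i\Phi=-\la(1-|\Phi|^2)\Phi,\qquad \epsilon_{ijk}D_jB_k=\Phi\times D_i\Phi .
\end{equation}

In 1974 't~Hooft \cite{H} and Polyakov \cite{P} introduced the radial ansatz
\begin{equation}\label{ansatz}
A_i=\frac{1-K(r)}r\,e_i\times\hat x,\qquad \Phi=h(r)\hat x,\qquad r=|x|,\quad \hat x=x/r,
\end{equation}
whose energy is
$$e_\la(K,h)=4\pi\int_0^\infty K'^2+\frac{(1-K^2)^2}{2r^2}+\frac{r^2}2h'^2+K^2h^2+\frac\la4r^2(1-h^2)^2\,dr .$$
The functional $e_\la$ has a minimizer with $0\le K,h\le1$. It satisfies $K(0)=h(\infty)=1$ and $K(\infty)=h(0)=0$, and the pair \eqref{ansatz} is a smooth solution of \eqref{EL} of charge one (see \cite{TFS}, \cite{Ra}, \cite{JT}). For each $\la$ we fix such a minimizer and denote by $m_\la$ the corresponding pair, the 't~Hooft--Polyakov monopole.

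In the limiting case $\la=0$, Bogomolny's inequality $\E_0\ge4\pi|N|$ \cite{Bo} shows that the explicit radial solution of \cite{PS} is an absolute minimizer. For $\la>0$ this inequality is no longer sharp: numerically, $\E_\la(m_\la)/4\pi$ increases from $1$ to about $1.787$ (see \cite{KZ}). The rigorous results that we know in the literature for $\la>0$ concern minimization within symmetric classes (Plohr, Dostoglou) and min-max theory (Groisser); an account is given in the introduction of \cite{CFL}. Small nonradial fluctuations of $m_\la$ were examined in the physics literature \cite{Ba}. The closest theorem to ours is due to Rivi\`ere \cite{Ri}, who treated the analogous minimization problem for abelian vortices in the plane at large coupling.

The usual routes to symmetry are not available for \eqref{I}. The system \eqref{EL} has no maximum principle suited to moving planes, rearrangements do not see the charge, and reflecting one half of a configuration across a plane produces charge zero. This leaves the following basic question:

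\medskip
\centerline{\em Does the 't~Hooft--Polyakov monopole belong to ${\mathcal M}_\la$?}
\medskip

\noindent Our main result answers it for large coupling.

\begin{thm}\label{main}
There exists $\la_0$ such that for every $\la\ge\la_0$ the set ${\mathcal M}_\la$ consists exactly of the pairs obtained from $m_\la$ by a translation and a gauge transformation. Moreover $\E_\la(A,\Phi)\ge\E_\la(m_\la)$ whenever $N(A,\Phi)\neq0$.
\end{thm}

\begin{cor}[Infinite coupling]\label{infty}
The infimum of $\frac12\int|B|^2+|D\Phi|^2$ over all pairs with $|\Phi|=1$ a.e.\ and nonzero charge equals the infimum over the pairs \eqref{ansatz} with $h\equiv1$.
\end{cor}

\begin{remark}
The number $\la_0$ comes from a compactness argument and is not explicit. We prove nothing about the range $0<\la<\la_0$.
\end{remark}

\begin{remark}
The plan of the proof is taken from the work of Georgiev, Prinari and Visciglia \cite{GPV} on the Schr\"odinger--Poisson--Slater energy. In a limiting regime, compactness places every centered minimizer in a class which contains the radial solution, and nondegeneracy shows that the two coincide. Two new difficulties arise here. First, the limit problem $\la=\infty$ has to be solved, and its competitors may have many singular points. We do this by a min-cut argument, inspired by the reduction of many singularities to one in \cite{BCL}. Second, the limit is singular, so we replace the implicit function theorem by a coercivity estimate which is uniform in $\la$.

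We also use the division trick and the Pohozaev identity of Mironescu \cite{M} (see also \cite{LM}, \cite{MP}). Topological densities weighted by the radial profile were recently used for planar skyrmions in \cite{D}.
\end{remark}

\begin{notation}
We set $\ep=\la^{-1/2}$ and always assume that $\la$ is large. The constants $c,C>0$ do not depend on $\la$. We fix $C_0=1+e_\la(e^{-r},1)$, which is independent of $\la$ and exceeds $\E_\la(m_\la)$. The ball of center $x$ and radius $t$ is $\BB_t(x)$, and $\BB_t=\BB_t(0)$. Integrals with no domain are over $\R^3$. The subscripts $r$ and $T$ denote the radial and the tangential part with respect to the space index.

Where $\Phi\ne0$ we put $n=\Phi/|\Phi|$, $J=n\times$, and
$$w_i=D_in,\qquad s=\tfrac12|w|^2,\qquad b_i=n\cdot B_i,\qquad B_i^\perp=B_i-b_in,$$
$$q=B_i\cdot w_i,\qquad \omega_i=\tfrac12\epsilon_{ijk}\,n\cdot(w_j\times w_k),\qquad f=b+\omega .$$
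The fields $s,b,q,\omega,f$ are gauge invariant, and $|\omega|\le s$. For the profile of $m_\la$ we write
$$\ka=-K'/K,\qquad \beta=(1-K^2)/r^2,\qquad s_0=K^2/r^2 .$$
Thus $m_\la$ has $s=s_0$, $\omega=s_0\hat x$, $b=\beta\hat x$, $B^\perp=\ka w$ and $q=2\ka s_0$.
\end{notation}

\section{A problem with more competitors}

It is convenient to allow every nonzero charge. Let ${\mathcal N}_\la$ be the set of minimizers of
$$\inf_{N(A,\Phi)\neq0}\E_\la(A,\Phi).$$
The map $\Phi\mapsto-\Phi$ preserves the energy and reverses the charge. Hence Theorem \ref{main} follows from the next statement.

\begin{prop}\label{equiv}
For $\la$ large, ${\mathcal N}_\la$ is not empty, and each of its elements coincides with $m_\la$ up to a translation, a gauge transformation and the sign of $\Phi$.
\end{prop}

We begin with some classical identities \cite{H}, \cite{AFG}. From $[D_i,D_j]=F_{ij}\times$, the Bianchi identity $D_iB_i=0$ and a direct expansion, one has on $\{\Phi\ne0\}$
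\begin{equation}\label{ids}
\epsilon_{ijk}D_jw_k=JB_i^\perp,\qquad \dv b=q=-\dv\omega,
\end{equation}
\begin{equation}\label{hooft}
f_i=\tfrac12\epsilon_{ijk}\,n\cdot(\de_jn\times\de_kn)-\big(\curl (A\cdot n)\big)_i .
\end{equation}
By \eqref{hooft}, the flux of $f$ through a sphere is $4\pi$ times the degree of $n$ on it. Consequently, if the energy is finite, $\Phi\in H^2_{loc}$ and $|\Phi|\ge\frac12$ outside $\BB_R$, then
\begin{equation}\label{deg}
N(A,\Phi)=\deg(n,\de\BB_R).
\end{equation}
Indeed $\int_{\BB_t}B_i\cdot D_i\Phi$ is the flux of $|\Phi|b$ through $\de\BB_t$ for a.e.\ $t>R$, and $f-|\Phi|b=\omega+(1-|\Phi|)b$ is integrable outside $\BB_R$.

We shall use Uhlenbeck's theorems \cite{U}, \cite{W} in the following form. There is $r_0\in(0,1)$ such that, if $\int|B|^2\le2C_0$, then on every ball of radius $2r_0$ there is a gauge with $\dv A=0$ and $\|A\|_{H^1}\le C$ (a Coulomb gauge). Moreover, every sequence with $\int|B|^2\le2C_0$ has a subsequence which converges weakly in $H^1_{loc}(\R^3)$ after gauge transformations.

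\begin{prop}\label{exist}
The set ${\mathcal N}_\la$ is not empty. Its elements are, in a suitable gauge, smooth solutions of \eqref{EL} with $|\Phi|\le1$ and $|\Phi|\to1$ at infinity.
\end{prop}

{\bf Proof.}
Here $\la$ is fixed. Take a minimizing sequence $(A^k,\Phi^k)$ with energy at most $C_0$. By the Bianchi identity and a cutoff, the charge does not change if we add to $\Phi^k$ a field $\psi\in L^6$ with $D\psi\in L^2$. Since $\|\psi\|_{L^6}\le C\|D\psi\|_{L^2}$, we can minimize the energy over such $\psi$. So we may assume that $\Phi^k$ solves the first equation in \eqref{EL}.

Then $(|\Phi^k|-1)_+$ is subharmonic and belongs to $L^2$, hence $|\Phi^k|\le1$. By elliptic regularity, a local $H^1$ bound on $A^k$ gives an interior $H^2$ bound on $\Phi^k$. Thus the functions $|\Phi^k|$ are uniformly H\"older continuous on $\R^3$. Because of the potential term, $|\Phi^k|\to1$ at infinity, and $\{|\Phi^k|\le\frac12\}$ is covered by a bounded number of unit balls.

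Along a subsequence, this set is therefore covered by a fixed number of balls of a fixed radius $R$ whose mutual distances diverge. By \eqref{deg}, $\Phi^k$ has nonzero degree on the boundary of one of them, which we translate to $\BB_R$. After gauge transformations and along a subsequence, $A^k\rightharpoonup A$ in $H^1_{loc}$, and $\Phi^k\to\Phi$ weakly in $H^2_{loc}$ and locally uniformly. The limit has nonzero charge by \eqref{deg}, so it is a minimizer by lower semicontinuity.

Compactly supported variations preserve the charge. Hence every minimizer is a weak solution of \eqref{EL}, and it is smooth in a suitable gauge \cite[Chapter V]{JT}. The properties of $|\Phi|$ follow as above.
\hfill$\Box$

\begin{lem}\label{basic}
Let $(A,\Phi)$ be a smooth solution of \eqref{EL} with $|\Phi|\le1$ and energy at most $C_0$. For every $x$, the Coulomb gauge on $\BB_{2r_0}(x)$ satisfies $\|A\|_{H^2(\BB_{r_0}(x))}\le C$. Moreover
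\begin{equation}\label{growth}
|D\Phi|\le\frac C\ep,\qquad \int_{\BB_t(x)}\frac12|D\Phi|^2+\frac\la4(1-|\Phi|^2)^2\le Ct\quad\forall t>0 .
\end{equation}
\end{lem}

{\bf Proof.}
In a Coulomb gauge $|\Delta A|\le C(|A||\nabla A|+|A|^3+|D\Phi|)$. This gives an interior bound first in $W^{2,3/2}$ and then in $H^2$. In particular $A$ is bounded, and $\|B\|_{L^2(\BB_t(x))}\le Ct$ for $t\le r_0$. The gradient bound is the interior estimate for the first equation in \eqref{EL} on balls of radius $\ep$.

Let $\mathsf e$ be the integrand in \eqref{growth}. Then $\de_i(D_i\Phi\cdot D_j\Phi-\delta_{ij}\mathsf e)=D_i\Phi\cdot(F_{ij}\times\Phi)$, and testing with the dilation field gives
$$\frac d{dt}\Big(\frac1t\int_{\BB_t(x)}\mathsf e\Big)\ge-\frac Ct\int_{\BB_t(x)}|B||D\Phi|\ge-C,\qquad t\le r_0 .$$
We integrate from $t$ to $r_0$. For $t\ge r_0$ the bound is trivial.
\hfill$\Box$

\medskip
Next we collect uniform information on the radial profile. It solves
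$$K''=K(h^2-\beta),\qquad \Delta h=2s_0h-\la(1-h^2)h .$$

\begin{prop}\label{profile}
For $r>0$ we have $h'\ge0$, $\ka>0$ and
\begin{gather}
\frac r{\sqrt{r^2+5\ep^2}}\le h\le\min\Big\{1,\frac{Cr}\ep\Big\},\label{hb}\\
\ka'=\beta-(h^2-\ka^2),\qquad 1-\ka^2\ge\frac c{1+r^2},\qquad \ka^2\ge\frac12\ \hbox{ for } r\ge2,\label{kb}\\
\beta\le C(1+|\log r|)\quad\hbox{and}\quad\ka\le C\sqrt r\qquad\hbox{for } r\le1.\label{kb0}
\end{gather}
\end{prop}

{\bf Proof.}

{\em First step: monotonicity.}
Uniqueness for linear ODEs gives $K,h>0$. Also $K<1$, since $K''>0$ wherever $K=1$. The functions $p=-K'$ and $g=h'$ satisfy
\begin{align*}
-2p''+2\Big(h^2+\frac{3K^2-1}{r^2}\Big)p-4Khg&=\frac{4K\beta}r,\\
-(r^2g')'+\big(2K^2+\la r^2(3h^2-1)\big)g-4Khp+2g&=\frac{4K^2h}r .
\end{align*}
Apart from the term $2g$, the left sides define the second variation $Q(p,g)$ of $e_\la/4\pi$ in the direction $(-p,g)$, and $Q\ge0$ by minimality. Test the equations with $\zeta^2p_-$ and $\zeta^2g_-$, where $p_-,g_-\ge0$ are the negative parts and $\zeta\in C^\infty_c(0,\infty)$. We get
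$$\int_0^\infty\zeta^2\Big(\frac{4K\beta}rp_-+\frac{4K^2h}rg_-\Big)dr\le-Q(\zeta p_-,\zeta g_-)+\int_0^\infty\zeta'^2(2p^2+r^2g^2)\,dr .$$
The function $2p^2+r^2g^2$ is integrable, and is $O(r^2)$ at $0$. So we can let $\zeta\to1$ and obtain $p,g\ge0$. The first equation then excludes zeros of $p$.

{\em Second step: proof of \eqref{hb}.}
The upper bound follows from Lemma \ref{basic}. Regard $H=h/r$ and $H_1=(r^2+5\ep^2)^{-1/2}$ as radial functions on $\R^5$. They satisfy
$$\Delta H=-\big(2\beta+\la(1-r^2H^2)\big)H,\qquad \Delta H_1\ge-5H_1^3=-\la(1-r^2H_1^2)H_1 .$$
In particular $H(0)>0$. The quotient $z=H_1/H$ tends to $1$ at infinity, and $\dv(H^2\nabla z)\ge0$ on $\{z>1\}$. Hence $z\le1$.

{\em Third step: proof of \eqref{kb}.}
The first relation is the equation for $K$. Multiplying that equation by $K'$ and integrating, we find
$$\ka^2(r)=\int_r^\infty(h^2-\beta)\,d\mu_r,\qquad d\mu_r=\frac{2\ka(t)K^2(t)}{K^2(r)}\,dt,$$
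where $\mu_r$ is a probability measure. Thus $\ka<1$. For $t\ge2$ we have $h^2-\beta\ge\frac12$ by \eqref{hb}, so $\ka^2\ge\frac12$ there, and $K$ decays exponentially, uniformly in $\la$. On $[r+3,r+4]$ the density of $\mu_r$ is at least $c$ and $\beta\ge c/(1+r^2)$. Since $1-\ka^2(r)\ge\int\beta\,d\mu_r$, \eqref{kb} follows.

{\em Fourth step: proof of \eqref{kb0}.}
The function $k=1-K$ satisfies $0\le k\le r$, and hence $k''\ge2k/r^2-4$. This reads $(r^4(k/r^2)')'\ge-4r^2$, so $k/r^2\le1+\frac43|\log r|$ for $r\le1$. Finally $\beta\le2k/r^2$, $-K'\le\int_0^r\beta\,dt$ and $K\ge e^{-r}$.
\hfill$\Box$

\section{The compactness argument}

For $M\ge1$ let ${\mathcal U}_{\la,M}$ be the set of smooth finite energy solutions of \eqref{EL} such that $\Phi$ vanishes only at the origin, has degree one around it, and satisfies
\begin{equation}\label{class}
\frac hM\le|\Phi|\le Mh,\qquad |w|\le\frac M{r(1+r)} .
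\end{equation}
This set contains $m_\la$ if $M$ is large. The goal of this section is to show that it also contains every centered minimizer.

\begin{prop}\label{compact}
There is $M$ such that, for $\la$ large, every element of ${\mathcal N}_\la$ belongs to ${\mathcal U}_{\la,M}$ up to a translation, a gauge transformation and the sign of $\Phi$.
\end{prop}

We need two known classification results. In both, ``minimizing'' refers to compactly supported modifications.

\begin{itemize}
\item[(L1)] (\cite{BCL}, \cite{AL}) A map $u\in H^1_{loc}(\R^3;S^2)$ which minimizes the Dirichlet integral is either constant or, up to a translation, equal to $O\hat x$ with $O\in O(3)$.
\item[(L2)] (\cite{MP}) Let $u\in H^1_{loc}(\R^3;\R^3)$ be a nonconstant minimizer of $\int\frac12|\nabla u|^2+\frac14(1-|u|^2)^2$ whose energy in $\BB_R$ is $O(R)$. Then, up to a translation, $u=g(r)O\hat x$ with $O\in O(3)$. Here $g$ is a fixed increasing function with $g(0)=0$, $g'(0)>0$ and $g(\infty)=1$.
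\end{itemize}

\begin{prop}\label{zeros}
There is $t_0>0$ with the following property. Let $\la$ be large, $(A,\Phi)\in{\mathcal N}_\la$, $Z=\Phi^{-1}(0)$ and $d(x)=\min\{1,\operatorname{dist}(x,Z)\}$. Then $Z$ is finite, its points have index $\pm1$, and their mutual distances are at least $2t_0$. Moreover
\begin{gather}
c\min\{1,d/\ep\}\le|\Phi|\le C\min\{1,d/\ep\},\qquad |w|\le C/d,\label{point}\\
\int_{\BB_t(y)}s\ge2\pi t\qquad\forall y\in Z,\ t\le t_0,\label{mass}\\
\int\frac12|B|^2+s\le\E_\la(A,\Phi)+C\ep .\label{unit}
\end{gather}
On $\{d=1\}$ the functions $|B|$ and $|w|$ are bounded in $C^{1/2}$, uniformly in $\la$.
\end{prop}

{\bf Proof.}
Given $x_0$ and $t\le r_0/2$, we use the Coulomb gauge around $x_0$ and set $u(x)=\Phi(x_0+tx)$ and $\delta=\ep/t$. The map $u$ solves the first equation in \eqref{EL} with $\la$ replaced by $\delta^{-2}$, for a divergence free connection which is $O(t)$ in $L^\infty$.

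{\em First step: if $|Du|\le L$ on $\BB_2$, then $1-|u|^2\le C_L\delta^2$ on $\BB_{3/2}$ and $\|u\|_{C^{1,1/2}(\BB_1)}\le C_L$.}

We argue as in \cite{BBH}. For the first bound we may assume that $\delta$ is small. The function $\psi=1-|u|^2$ is $2L$-Lipschitz, and $\int_{\BB_2}\psi^2\le C\delta^2$ by \eqref{growth}. So $\psi\le\frac12$ on $\BB_{7/4}$, and there $\Delta\psi\ge\delta^{-2}\psi-2L^2$. The maximum principle gives $\psi\le2L^2\delta^2+Ce^{-c/\delta}$ on $\BB_{3/2}$. Hence $\Delta u$ is bounded on this ball, which gives the second bound.

{\em Second step: blow-up limits.}

Consider minimizers with $\la_k\to\infty$, rescaled around arbitrary points with $t_k\to0$. We pass to subsequences freely.

Suppose that $\delta_k\to\delta\in(0,\infty)$. By \eqref{growth} and the first step, $u_k\to u$ in $C^1_{loc}$. Comparing $u_k$ with $u_k+\varphi$ for compactly supported $\varphi$, we see that $u$ minimizes the Ginzburg--Landau energy with parameter $\delta$. Its energy grows at most linearly by \eqref{growth}. So $u$ is a constant of modulus one or a dilate of a map in (L2).

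Suppose instead that $\delta_k\to0$, and that $Du_k$ is locally bounded outside a locally finite set $\Sigma$. Then $u_k\to u$ weakly in $H^1_{loc}(\R^3)$ and in $C^1_{loc}(\R^3\setminus\Sigma)$, with $|u|=1$. We claim that (L1) applies to $u$. Let $\tilde u$ be an $S^2$-valued map equal to $u$ outside a ball. Choose a closed spherical shell which surrounds this ball and misses $\Sigma$, and a cutoff $\zeta$ which passes from $0$ to $1$ across the shell. Compare $u_k$ with the map equal to $\tilde u$ inside the shell, to $u_k$ outside it, and on the shell to
$$(1-\zeta+\zeta|u_k|)\,\frac{(1-\zeta)u+\zeta u_k}{|(1-\zeta)u+\zeta u_k|}.$$
On the shell this map tends to $u$ in $C^1$, and its potential energy is $O(\delta_k^2)$ by the first step. Lower semicontinuity proves the claim.

{\em Third step: the cores.}

Blow up around zeros with $t_k=\ep_k$. The limit vanishes at the origin, so it is $g(r)O\hat x$. The convergence is in $C^1_{loc}$ and $g'(0)>0$. Hence, for every $L$ and for $\la$ large depending on $L$, each $y\in Z$ has index $\pm1$ and
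\begin{equation}\label{core}
|\Phi(x)|\ge\tfrac12g(|x-y|/\ep)\qquad\hbox{for }|x-y|\le L\ep .
\end{equation}
Since $Z$ is compact, it is finite.

{\em Fourth step: $|D\Phi|\le C/d$.}

Otherwise $d(z_k)|D\Phi^k(z_k)|\to\infty$ along a sequence, and $\la_k\to\infty$ by \eqref{growth}. Let $x_k$ maximize $(d(z_k)-|x-z_k|)|D\Phi^k(x)|$, and blow up around $x_k$ with $t_k=|D\Phi^k(x_k)|^{-1}$. Then $t_k\to0$ and $\delta_k\le C$. On balls which exhaust $\R^3$, the maps $u_k$ have no zeros and satisfy $|Du_k|\le2$. The limit is of class $C^1$ with $|\nabla u(0)|=1$. This is impossible in case (L1). In case (L2) the limit has a zero of nonzero index, so $u_k$ has a zero nearby, again a contradiction.

The first step now gives
\begin{equation}\label{modulus}
1-|\Phi|^2\le C\ep^2/d^2 .
\end{equation}
Together with \eqref{core}, \eqref{growth} and $|w|\le|D\Phi|/|\Phi|$, this proves \eqref{point}. Near $\{d=1\}$ the field $\Phi$ is bounded in $C^{1,1/2}$ and $\Delta A$ is bounded in $L^6$, in the local Coulomb gauges. This gives the H\"older bounds.

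{\em Fifth step: separation of the zeros.}

Suppose that the least distance $t_k$ between two zeros tends to $0$ as $\la_k\to\infty$, and blow up at scale $t_k$ around one point of a closest pair. By \eqref{core}, $\delta_k\to0$. The rescaled zero sets converge to a $1$-separated set $\Sigma$ with at least two points. By the fourth and second steps, (L1) applies to the limit. But the limit has degree $\pm1$ around each point of $\Sigma$, a contradiction.

{\em Sixth step: proof of \eqref{mass} and \eqref{unit}.}

The flux of $f$ through small spheres around $y\in Z$ is $\pm4\pi$, and $|f|\le s+|b|$. Hence $\int_{\BB_t(y)}s\ge4\pi t-Ct^{3/2}$, which gives \eqref{mass} for $t_0$ small. By \eqref{point} and \eqref{modulus}, $\int_{\BB_{t_0}(y)}(1-|\Phi|^2)s\le C\ep$. Since $|\Phi|^2s\le\frac12|D\Phi|^2$, each of these balls carries energy at least $\pi t_0$, so their number is bounded. Outside them $(1-|\Phi|^2)s\le C\ep^2|D\Phi|^2$. This proves \eqref{unit}.
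\hfill$\Box$

\medskip
It remains to show that there is only one zero. We think of two copies of $\R^3$. Flux leaves the zeros, moves in the first copy along $\omega$, passes to the second copy with density $q$, and escapes to infinity along $b$. The next proposition says that one of the zeros cannot be separated from infinity at a cost less than $4\pi$.

Call a pair of sets $\Omega=(\Omega_1,\Omega_2)$ {\em admissible} if $\Omega_2$ is bounded and both sets are Boolean combinations of finitely many balls whose boundaries miss $Z$. Using reduced boundaries, put
$$\cut(\Omega)=\int_{\de\Omega_1}s+\int_{\Omega_1\triangle\Omega_2}|q|+\int_{\de\Omega_2}|b| .$$

\begin{prop}\label{mincut}
In the setting of Proposition \ref{zeros}, there is $y\in Z$ such that $\cut(\Omega)\ge4\pi$ for every admissible $\Omega$ with $y\in\Omega_1$.
\end{prop}

{\bf Proof.}
Let $\nu$ be the sum of the Dirac masses at the zeros, weighted by their indices. By \eqref{ids} and \eqref{hooft}, $\dv b=q$ and $\dv\omega=4\pi\nu-q$ in the sense of distributions on $\R^3$, and $\omega,q\in L^1$. Hence
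$$4\pi\nu(\Omega_1)=\operatorname{flux}(\omega,\de\Omega_1)+\int_{\Omega_1}q-\int_{\Omega_2}q+\operatorname{flux}(b,\de\Omega_2).$$
In particular $\int q=4\pi\nu(\R^3)=4\pi N\ne0$. Since $\nu$ takes integer values,
\begin{equation}\label{neutral}
\cut(\Omega)<4\pi\quad\Longrightarrow\quad\nu(\Omega_1)=0 .
\end{equation}

Suppose that the statement fails. Then there is a finite family of admissible pairs, each with cut less than $4\pi$, whose first components cover $Z$. The balls involved divide each copy of $\R^3$ into finitely many cells. We take the cells of both copies as the vertices of a graph. Two cells of the first (second) copy are joined by an edge whose weight is the integral of $s$ (of $|b|$) over their interface. The two copies of one cell are joined by an edge whose weight is the integral of $|q|$ over it.

A pair made of cells is then a set of vertices, and its cut is the total weight of the edges leaving this set. Checking edge by edge, one has the standard inequality
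$$\cut(\Omega\setminus\Omega')+\cut(\Omega'\setminus\Omega)\le\cut(\Omega)+\cut(\Omega').$$
We now uncross the family, as is customary for network flows (cf.\ \cite{GH}). If two members $\Omega,\Omega'$ share a vertex, then $\cut(\Omega\setminus\Omega')\le\cut(\Omega)$, after exchanging them if necessary. We replace $\Omega$ by $\Omega\setminus\Omega'$. This preserves the union of the family and lowers the sum of the cardinalities. After finitely many steps the members are disjoint, and \eqref{neutral} gives $\nu(\R^3)=0$, a contradiction.
\hfill$\Box$

\medskip
{\bf Proof of Proposition \ref{compact}.}
It suffices to show that every sequence of minimizers with $\la_k\to\infty$ has a subsequence which satisfies the conclusion for some $M$. We translate the point of Proposition \ref{mincut} to the origin, and we omit the index $k$ from the fields.

{\em First step: the limit profile.}

By Proposition \ref{profile}, along a subsequence the profiles $K_{\la_k}$ converge locally uniformly on $[0,\infty)$ and in $C^1_{loc}(0,\infty)$. In this proof only, $K,\ka,\beta,s_0$ refer to the limit. They satisfy \eqref{kb} with $h=1$, and \eqref{kb0}. The equation $K''=K(1-\beta)$ gives $K<1$, that is $\beta>0$. Also $\ka>0$, because at a zero $r>0$ of $\ka\ge0$ we would have $\ka''=-2\beta/r<0$. By \eqref{unit}, minimality and dominated convergence,
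\begin{equation}\label{upper}
\int\frac12|B|^2+s\le e_{\la_k}(K_{\la_k},1)+C\ep_k\longrightarrow E_*:=\int\frac12\beta^2+(1+\ka^2)s_0 .
\end{equation}

{\em Second step: the matching lower bound.}

Set $Y(r)=\int_r^\infty\beta\,dt$ and $X=Y+\ka$. Then $X'=-(1-\ka^2)<0$ and $X(0)=Y(0)=:\tau_0$. For $0<\tau<\tau_0$ let $\Omega^\tau=(\{X>\tau\},\{Y>\tau\})$. The first set is a centered ball or $\R^3$, and the second is a smaller centered ball. By Proposition \ref{mincut}, $\cut(\Omega^\tau)\ge4\pi$ for all but finitely many $\tau$. By the coarea formula,
$$\int_0^{\tau_0}\cut(\Omega^\tau)\,d\tau=\int(1-\ka^2)s+\ka|q|+\beta|b| .$$
If $s,|q|,|b|$ are replaced by $s_0,2\ka s_0,\beta$, each of these cuts equals $4\pi$, since $2\ka K^2=-(K^2)'$. Therefore $E_*=4\pi\tau_0-\frac12\int\beta^2$. Choosing $\iota(x)=\pm1$ with $\iota q=|q|$, we obtain
\begin{multline*}
\int\Big(\frac12|B|^2+s\Big)-E_*\\
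=\frac12\int(|b|-\beta)^2+\frac12\int|B^\perp-\iota\ka w|^2+\int_0^{\tau_0}\big(\cut(\Omega^\tau)-4\pi\big)\,d\tau .
\end{multline*}
The three terms on the right are nonnegative, so by \eqref{upper} they tend to zero. In particular
\begin{equation}\label{qs}
|q|-2\ka s=\iota\,(B^\perp-\iota\ka w)\cdot w\to0\quad\hbox{in }L^1(\R^3).
\end{equation}

{\em Third step: convergence of the densities.}

Let $S(r)=\int_{\de\BB_r}(s-s_0)$, and define $r'<r$ by $Y(r')=X(r)$. Then
$$\cut(\Omega^{X(r)})-4\pi=S(r)+\int_{\BB_r\setminus\BB_{r'}}(|q|-2\ka s_0)+\int_{\de\BB_{r'}}(|b|-\beta).$$
For $\tau=X(r)$ we have $|d\tau|=(1-\ka^2)\,dr=\beta(r')\,dr'$, and $\beta\in L^2(\R^3)$. Hence the second step gives $|S(r)|\le\gamma_k(r)+2\int_0^r|S|$, where $\gamma_k\to0$ in $L^1(0,R)$ for every $R$. By Gronwall's lemma, $S\to0$ in $L^1(0,R)$.

It follows that $\int_{\BB_R}\frac12|B|^2+s$ converges to the corresponding part of $E_*$. By \eqref{upper},
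\begin{equation}\label{tight}
\lim_{R\to\infty}\limsup_{k\to\infty}\int_{\R^3\setminus\BB_R}\frac12|B|^2+s=0 .
\end{equation}
With \eqref{qs} this gives $\int|q|\to\int2\ka s_0=4\pi$. Since $\int q=4\pi N\neq0$, we have $N=\pm1$ for large $k$, and we choose the sign of $\Phi$ so that $N=1$. Then $q-|q|\to0$ in $L^1$.

So the flux of $b$ through $\de\BB_r$ converges boundedly to $\int_{\BB_r}2\ka s_0=4\pi r^2\beta$. As $|b|\to\beta$ in $L^2$, expanding $|b-\beta\hat x|^2$ shows that $b\to\beta\hat x$ in $L^2_{loc}$. Taking the divergence and using \eqref{qs}, we conclude that $s\to s_0$ in the sense of distributions on $\R^3\setminus\{0\}$.

{\em Fourth step: there is only one zero.}

Suppose that there are zeros $y_k\ne0$ along a subsequence. Then $|y_k|\ge2t_0$, and $y_k$ is bounded by \eqref{mass} and \eqref{tight}. At a limit point $y\ne0$, \eqref{mass} and the third step give $\int_{\BB_{2t}(y)}s_0\ge2\pi t$ for all small $t$. This is absurd, since $s_0$ is bounded near $y$.

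{\em Fifth step: decay.}

By \eqref{point} and \eqref{hb}, it only remains to prove that $|w|\le Cr^{-2}$ for $r\ge1$. By \eqref{ids}, $\epsilon_{ijk}D_j(Jw_k)=2\omega_in-B_i^\perp$. Testing the second equation in \eqref{EL} with $\zeta^2Jw_i$, where $\zeta\ge0$ vanishes near the origin, we get
$$\int\zeta^2\big(|\Phi|^2|w|^2+|B^\perp|^2\big)\le\int\zeta^2|b||w|^2+2\zeta|\nabla\zeta||B^\perp||w| .$$
Hence $\int\zeta^2(|\Phi|^2-|b|)|w|^2\le\int|\nabla\zeta|^2|w|^2$. Since $w\in L^2$, this holds for bounded Lipschitz $\zeta$.

By \eqref{tight}, \eqref{modulus} and the H\"older bound on $|B|$, there is $R$ such that $|\Phi|^2-|b|\ge\frac12$ outside $\BB_R$ for large $k$. Take $\zeta=0$ on $\BB_R$ and $\zeta=\min\{e^{r/2},L\}$ outside $\BB_{R+1}$, and let $L\to\infty$. We obtain $\int e^r|w|^2\le C$. The H\"older bound on $|w|$ turns this into $|w|\le Ce^{-cr}$ for $r\ge1$.
\hfill$\Box$

\section{The local uniqueness argument}

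In this section $M$ is fixed, constants may depend on $M$, and $(K,h)$ is again the profile of $m_\la$. Let $(A,\Phi)\in{\mathcal U}_{\la,M}$. We measure its distance from $m_\la$ by gauge invariant quantities.

Use indices $1,2$ for a positively oriented orthonormal frame tangent to $\de\BB_r$. Set $w^*=(-Jw_2,Jw_1)$ and $w^\pm=\frac12(w_T\pm w^*)$. These are the conformal and anticonformal parts of $w_T$. They are orthogonal, and $\omega_r=\frac12(|w^+|^2-|w^-|^2)$. We define
$$s_T=\tfrac12|w_T|^2,\qquad \eta=s-\omega_r=\tfrac12|w_r|^2+|w^-|^2,$$
$$\tilde b=b-\beta\hat x,\qquad G=B^\perp-\ka w,\qquad \theta=|\Phi|/h,\qquad \sigma=\theta^2-1,$$
$$\DD=\int|\tilde b|^2+|G|^2+\frac\eta{1+r^2},\qquad \Theta=\int(\de_r\theta)^2 .$$
Both integrals are finite, and they vanish for $m_\la$. By \eqref{ids}, and since $f$ has flux $4\pi$ through every centered sphere,
\begin{equation}\label{lin}
\dv\tilde b=q-2\ka s_0=2\ka(s-s_0)+G\cdot w,\qquad \int_{\de\BB_r}(\omega_r-s_0+\tilde b_r)=0 .
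\end{equation}
Since $\theta\le M$ and $\sigma\in L^2$, Hardy's inequality gives
\begin{equation}\label{hardy}
\int\frac{\sigma^2}{r^2}\le C\Theta .
\end{equation}

The next estimate plays the role of nondegeneracy.

\begin{prop}\label{nondeg}
For every $(A,\Phi)\in{\mathcal U}_{\la,M}$,
$$\int\min\{r,1\}^2\big((s_T-s_0)^2+(s-s_0)^2\big)\le C\DD .$$
\end{prop}

{\bf Proof.}
We regard functions on $\de\BB_r$ as functions on $S^2$, with $L^2(S^2)$ norm $\|\cdot\|$. The function $a(r)=r^2f_r-1$ has mean zero on $S^2$, and we write $\|a\|_{-1}=\|\nabla\Delta^{-1}_{S^2}a\|$.

{\em First step: an estimate on each sphere.}

Fix $r$, and pull back $A$ and $n$ from $\de\BB_r$ to $S^2$. The covariant derivative of $n$ becomes $W=rw_T$, and $|W|\le M_r:=M/(1+r)$. Since $n$ has degree one, there is a gauge on $S^2$ in which $n=\hat x$. After a further rotation about $\hat x$, the $1$-form $\alpha=A\cdot n$ is co-closed. By \eqref{hooft}, $\curl\alpha=-a$, so $\|\alpha\|=\|a\|_{-1}$.

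In this gauge $W$ is an endomorphism of $TS^2$, of the form $W=p_1\,\mathrm{Id}+p_2J+W^-$ with $W^-=rw^-$. The tangential projection of $D$ is $\nabla+\alpha J$, where $\nabla$ is the Levi-Civita connection. So the radial component of the first identity in \eqref{ids} reads
$$J\nabla p_1-\nabla p_2=r^2JB_r^\perp-J(\alpha_1W_2-\alpha_2W_1)-(\nabla_1W^-_2-\nabla_2W^-_1).$$
Let $\bar p_j$ be the mean of $p_j$, and solve $-\Delta_{S^2}\varphi_j=p_j-\bar p_j$. Testing with $J\nabla\varphi_1-\nabla\varphi_2$, and integrating the last term by parts, we get
$$\|p_1-\bar p_1\|+\|p_2-\bar p_2\|\le C\big(r^2\|B_r^\perp\|+M_r\|a\|_{-1}+r\|w^-\|\big).$$
Now $r^2s_T=p_1^2+p_2^2+\frac12|W^-|^2$. Hence the $L^2$ distance of $r^2s_T$ from its mean is at most $CM_r$ times the last right side. By \eqref{lin}, the mean of $s_T-s_0$ equals the mean of $|w^-|^2-\tilde b_r$. Since $B_r^\perp=\ka w_r+G_r$, we arrive at
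$$\|s_T-s_0\|\le C\Big(\frac{\|w^-\|}{r(1+r)}+\frac{\|w_r\|}{1+r}+\|G\|+\|\tilde b\|+\frac{\|a\|_{-1}}{r^2(1+r)^2}\Big).$$
Also $s-s_T=\frac12|w_r|^2\le C|w_r|/(r(1+r))$. We square, multiply by $r^2\min\{r,1\}^2$ and integrate in $r$. The proposition then follows once we show that
\begin{equation}\label{aim}
\int_0^\infty\frac{\|a\|_{-1}^2}{(1+r)^2}\,dr\le C\DD .
\end{equation}

{\em Second step: proof of \eqref{aim}.}

Fix $\chi\in C_c^\infty(2,3)$ with integral one, and let $\bar a=\int\chi a\,dr$. By the one-dimensional Hardy inequalities at $0$ and at infinity, the left side of \eqref{aim} is at most
$$C\int_0^\infty\min\{r,1\}^2\|\de_ra\|_{-1}^2\,dr+C\|\bar a\|_{-1}^2 .$$
Since $\dv f=0$, we have $\de_ra=-r\dv_{S^2}f_T$. Moreover $|f_T|\le|\tilde b|+|w_T||w_r|$. Thus $\|\de_ra\|_{-1}\le r\|\tilde b\|+M_r\|w_r\|$, and the first term is at most $C\DD$.

For $\psi\in H^1(S^2)$, the identity $f_r-r^{-2}=\tilde b_r-\eta+s-s_0$ and \eqref{lin} give
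$$\int_{S^2}\bar a\psi=\int\chi(r)\psi(\hat x)\Big(\tilde b_r-\eta+\frac{\dv\tilde b-G\cdot w}{2\ka}\Big)dx .$$
On the support of $\chi$, the functions $1/\ka$, $\ka'$ and $w$ are bounded by \eqref{kb} and \eqref{class}, and $\eta\le C\sqrt\eta$. After one integration by parts, the right side is at most $C\DD^{1/2}\|\psi\|_{H^1}$. Hence $\|\bar a\|^2_{-1}\le C\DD$.
\hfill$\Box$

\medskip
Next we derive two exact identities. They involve the densities
\begin{align*}
\cT&=\tfrac12(\de_r\theta)^2+\tfrac12\theta^2|w_r|^2,\\
\cS&=|w^-|^2+\tfrac12|\nabla_T\theta|^2+\tfrac\la4h^2\sigma^2+\sigma(s_T-s_0).
\end{align*}

\begin{prop}\label{identities}
For every $(A,\Phi)\in{\mathcal U}_{\la,M}$,
\begin{equation}\label{energy}
\E_\la(A,\Phi)-\E_\la(m_\la)=\int\frac12|\tilde b|^2+\frac12|G|^2-\ka^2\eta+h^2(\cS+\cT).
\end{equation}
Moreover the function $P(r)=\int_{\de\BB_r}(\cS-\cT)$ satisfies $P(0+)=0$ and
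\begin{equation}\label{poho}
P'(r)=\int_{\de\BB_r}\Big(\frac2r+\frac{4h'}h\Big)\cT+\frac{\la(r^2h^2)'}{4r^2}\sigma^2+{\mathcal R},
\end{equation}
where
$${\mathcal R}=\theta^2\big(2\ka\eta+G_r\cdot w_r+2G_T\cdot w^-\big)-\sigma\big(2\ka(s-s_0)+G\cdot w\big).$$
\end{prop}

{\bf Proof.}

{\em First step: proof of \eqref{energy}.}

Completing squares, and using $\dv b=q$ and $\ka'=\beta-(h^2-\ka^2)$, we find
$$\frac12|B|^2+h^2s=\frac12|\tilde b|^2+\frac12|G|^2+(h^2-\ka^2)\eta+\Big[\dv(\ka b)+(h^2-\ka^2)f_r-\frac12\beta^2\Big].$$
The integral of the bracket over $\BB_R$ differs from its value for $m_\la$ by $\ka(R)\int_{\de\BB_R}\tilde b_r$. This tends to $0$ as $R\to\infty$, by \eqref{lin} and \eqref{class}.

The rest of the energy density is $\frac12|\nabla(h\theta)|^2+\frac\la4(1-h^2\theta^2)^2+h^2\sigma s$. By the equation for $h$, it exceeds its value for $m_\la$ by
$$h^2\Big(\frac12|\nabla\theta|^2+\frac\la4h^2\sigma^2+\sigma(s-s_0)\Big)+\frac12\dv(\sigma h\nabla h).$$
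The field $\sigma h\nabla h$ is bounded and integrable, so its divergence does not contribute. It remains to observe that
\begin{equation}\label{ST}
\cS+\cT=\eta+\frac12|\nabla\theta|^2+\frac\la4h^2\sigma^2+\sigma(s-s_0).
\end{equation}

{\em Second step: proof of \eqref{poho}.}

The quotient $v=\Phi/h=\theta n$ solves
$$D_iD_iv+\frac{2h'}hD_rv+2s_0v-\la h^2\sigma v=0,$$
and $\cT=\frac12|D_rv|^2$. Consider
$$P_0(r)=\int_{\de\BB_r}\frac12|D_Tv|^2-s_0|v|^2+\frac\la4h^2\sigma^2-\frac12|D_rv|^2 .$$
Since $\theta^2(s_T-s_0)=\sigma(s_T-s_0)+|w^-|^2+\omega_r-s_0$, \eqref{lin} gives $P=P_0+\int_{\de\BB_r}\tilde b_r$.

Recall that $\Phi$ is smooth, $\Phi(0)=0$ and $h'(0)>0$. Therefore, as $r\to0$, $rD_rv\to0$ and $v(r\,\cdot)$ converges in $C^1(S^2)$ to the restriction $v_0$ of a linear map. Thus
$$P(0+)=P_0(0+)=\int_{S^2}\frac12|\nabla v_0|^2-|v_0|^2=0 .$$

Now write $P_0$ as an integral over $S^2$, differentiate, and use the equation for $v$ to eliminate $D_rD_rv$. Commuting $D_r$ with the angular derivatives produces a curvature term, and we obtain
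$$P_0'=\int_{\de\BB_r}\Big(\frac2r+\frac{4h'}h\Big)\cT+\frac{\la(r^2h^2)'}{4r^2}\sigma^2+2\ka s_0\theta^2+\sum_{j=1,2}D_jv\cdot(F_{rj}\times v).$$
Since $F_{r1}=-B_2$ and $F_{r2}=B_1$, the last sum equals
$$-\theta^2B_T\cdot w^*=\theta^2(-q+B_r\cdot w_r+2B_T\cdot w^-).$$
We add $\frac d{dr}\int_{\de\BB_r}\tilde b_r=\int_{\de\BB_r}(q-2\ka s_0)$. Substituting $B^\perp=\ka w+G$ and using \eqref{lin}, we get \eqref{poho}.
\hfill$\Box$

\begin{prop}\label{unique}
For every $M$ there are $c>0$ and $\la(M)$ such that
$$\E_\la(A,\Phi)-\E_\la(m_\la)\ge c(\DD+\Theta)\qquad\forall\la\ge\la(M),\ \forall(A,\Phi)\in{\mathcal U}_{\la,M}.$$
If $\DD+\Theta=0$, then $(A,\Phi)$ is gauge equivalent to $m_\la$.
\end{prop}

{\bf Proof.}
We split the integral in \eqref{energy} at the radius $\ell=\sqrt\ep$.

{\em First step: the exterior region.}

For $r\ge\ell$, \eqref{hb} and \eqref{kb} give $h^2\ge\frac12$ and $h^2-\ka^2\ge c/(1+r^2)$. Moreover
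$$\frac\la4h^4\sigma^2+h^2\sigma(s-s_0)\ge-\ep^2(s-s_0)^2\ge-\ep\min\{r,1\}^2(s-s_0)^2 .$$
By \eqref{ST} and Proposition \ref{nondeg},
\begin{equation}\label{out}
\int_{r>\ell}h^2(\cS+\cT)-\ka^2\eta\ge\int_{r>\ell}\Big(\frac{c\,\eta}{1+r^2}+\frac14(\de_r\theta)^2\Big)-C\ep\DD .
\end{equation}

{\em Second step: the interior region.}

Let $\tau\in(0,\frac12)$, to be fixed later; the constants below do not depend on it. Set $\Lambda(r)=\int_r^\ell(h^2-\tau)\,dt$. By \eqref{hb}, $h^2\ge\frac34$ for $r\ge4\ep$. So for $\ep$ small we have $0\le\Lambda\le\ell$ on $[0,\ell]$ and $\Lambda\ge\ell/8$ on $[0,4\ep]$. Consequently
\begin{equation}\label{weight}
2h^2-\tau+\frac{2\Lambda}r\ge1\qquad\hbox{on }(0,\ell].
\end{equation}
On $\BB_1$, \eqref{class} gives $|{\mathcal R}|\le C\big(\eta+|G|^2+\sigma^2/r^2+r^2(s-s_0)^2\big)$. By \eqref{hardy} and Proposition \ref{nondeg}, $\int_{\BB_1}|{\mathcal R}|\le C(\DD+\Theta)$. Since $h'\ge0$ and $P(0+)=0$, \eqref{poho} yields
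$$\int_{\BB_\ell}(h^2-\tau)(\cS-\cT)=\int_0^\ell\Lambda P'\,dr\ge\int_{\BB_\ell}\frac{2\Lambda}r\cT-C\ell(\DD+\Theta).$$
We add $\int_{\BB_\ell}\tau\cS+(2h^2-\tau)\cT$ to both sides and use \eqref{weight}:
$$\int_{\BB_\ell}h^2(\cS+\cT)\ge\int_{\BB_\ell}(\tau\cS+\cT)-C\ell(\DD+\Theta).$$
The only term of $\cS$ without a sign is $\sigma(s_T-s_0)$. By \eqref{hardy} and Proposition \ref{nondeg}, its $L^1(\BB_\ell)$ norm is at most $C(\Theta\DD)^{1/2}$. Furthermore $\theta\ge1/M$, and $\ka^2\le C\ell$ on $\BB_\ell$ by \eqref{kb0}. Hence
\begin{multline}\label{in}
\int_{\BB_\ell}h^2(\cS+\cT)-\ka^2\eta\\
\ge\int_{\BB_\ell}\Big(c\tau\eta+\frac12(\de_r\theta)^2\Big)-C\tau(\Theta\DD)^{1/2}-C\ell(\DD+\Theta).
\end{multline}

{\em Third step: coercivity.}

We insert \eqref{out} and \eqref{in} in \eqref{energy} and apply Young's inequality to the term $C\tau(\Theta\DD)^{1/2}$. This gives
$$\E_\la(A,\Phi)-\E_\la(m_\la)\ge(c\tau-C\tau^2)\DD+\frac18\Theta-C\sqrt\ep\,(\DD+\Theta).$$
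The desired inequality follows by choosing first $\tau$ and then $\ep$ small.

{\em Fourth step: the case $\DD=\Theta=0$.}

By \eqref{hardy} and Proposition \ref{nondeg}, $|\Phi|=h$ and $s=s_0$. Also $w_r=0$, $w^-=0$ and $B^\perp=\ka w$. Thus $(n,rw_1/K,rw_2/K)$ is a positively oriented orthonormal frame. It defines a smooth gauge transformation $g$ on $\R^3\setminus\{0\}$, after which $\Phi=h\hat x$ and $w_i=K\de_i\hat x$, exactly as for $m_\la$.

In this gauge the two connections differ by $\alpha_i\hat x$ for some $1$-form $\alpha$. They have the same $w$ and the same $B^\perp$, so the first identity in \eqref{ids} gives $\epsilon_{ijk}\alpha_jJw_k=0$. Since $w$ has rank two, $\alpha=0$. Finally, $g$ intertwines two connections which are smooth on $\R^3$. Hence $\nabla g$ is bounded near the origin, and by bootstrapping $g$ extends smoothly across it.
\hfill$\Box$

\section{Proof of Proposition \ref{equiv} and Corollary \ref{infty}}

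Let $M$ be given by Proposition \ref{compact}, and let $\la$ be so large that Propositions \ref{compact} and \ref{unique} both apply. By Proposition \ref{exist}, ${\mathcal N}_\la\ne\emptyset$. Take any $(A,\Phi)\in{\mathcal N}_\la$. After a translation, a gauge transformation and possibly a change of sign of $\Phi$, it belongs to ${\mathcal U}_{\la,M}$. Since $m_\la$ is a competitor, $\E_\la(A,\Phi)\le\E_\la(m_\la)$. Proposition \ref{unique} then forces $\DD=\Theta=0$, so $(A,\Phi)$ is gauge equivalent to $m_\la$. This proves Proposition \ref{equiv}, and with it Theorem \ref{main}.

For Corollary \ref{infty}, let $(A,\Phi)$ have $|\Phi|=1$ a.e.\ and nonzero charge. Its energy does not depend on $\la$. By Theorem \ref{main} and \eqref{hb}, for all large $\la$ this energy is at least
$$e_\la(K,h)\ge e_\la(K,1)-4\pi\int_0^\infty(1-h^2)\,dr\ge e_\la(K,1)-C\ep,$$
where $(K,h)$ is the profile of $m_\la$. The number $e_\la(K,1)$ is the energy of a pair \eqref{ansatz} with $h\equiv1$, so letting $\la\to\infty$ gives one inequality between the two infima. The other is immediate, since such pairs have charge one.
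\hfill$\Box$

\end{document}
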